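\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\divx}{\operatorname{div}_x}
\newcommand{\curlx}{\operatorname{curl}_x}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bw}{\overline{w}}

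\begin{document}

\title{\bf On non-uniqueness of entropy solutions to the equations of compressible potential flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study irrotational motions of an inviscid barotropic gas in two or more space dimensions. Elling conjectured that entropy solutions of this model are unique, the known ill-posedness of the Euler system being attributed to vorticity. We disprove the conjecture. Every smooth potential flow can be approximated uniformly by H\"older continuous potential flows that conserve mass, momentum and energy locally and that branch, at every time, into uncountably many flows of the same kind. Near a constant state these solutions are global in time. We also obtain continuous potential flows that dissipate energy strictly, and the corresponding results for relativistic fluids. The proof combines convex integration by sound waves with a linear solution operator of parabolic type.
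\end{abstract}

{\bf Keywords:} compressible potential flow, Euler system, entropy solutions, convex integration

{\bf Mathematics Subject Classification.} 35Q31, 76N10, 35L72, 35D30, 35A02.

\section{Introduction}

The irrotational motion of an inviscid barotropic gas is governed by the equations of \emph{compressible potential flow},
\begin{equation}\label{pf}
\left\{\begin{aligned}
&\p_t\vr+\divx(\vr v)=0,\\
&\p_t v+\nabla_x\Big(\tfrac12|v|^2+h(\vr)\Big)=0,\\
&\curlx v=0.
\end{aligned}\right.
\end{equation}
Here $\vr(t,x)>0$ is the density and $v(t,x)\in\R^d$, $d\ge2$, is the velocity. The enthalpy $h$ is related to the pressure $p$ by $h'(\vr)=p'(\vr)/\vr$. In terms of a velocity potential, \eqref{pf} is a single quasilinear wave equation. Smooth solutions also satisfy the momentum balance of the Euler system,
\begin{equation}\label{mom}
\p_t(\vr v)+\divx(\vr v\otimes v)+\nabla_xp(\vr)=0,
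\end{equation}
and the energy balance
\begin{equation}\label{en}
\p_tE+\divx\big((E+p(\vr))v\big)=0,\qquad E=\tfrac12\vr|v|^2+\vr h(\vr)-p(\vr).
\end{equation}
A bounded weak solution of \eqref{pf}, or of the Euler system, is called an \emph{entropy solution} if \eqref{en} holds with ``$\le$'' in place of ``$=$''.

Entropy solutions of the Euler system are known not to be unique. De Lellis and Sz\'ekelyhidi \cite{DS10} proved this by convex integration. Chiodaroli \cite{Ch} treated regular initial densities, and Chiodaroli, De Lellis and Kreml \cite{CDK} treated Riemann data and Lipschitz data. The data that admit infinitely many solutions are dense in Lebesgue norms. This is due to Chen, Vasseur and Yu \cite{CVY1} under the integrated energy inequality, to Chiodaroli and Feireisl \cite{CF} for local-in-time entropy solutions, and to Boutros and Markfelder \cite{BM} for global ones. In H\"older classes, Giri and Kwon \cite{GK} obtained non-unique entropy solutions with any exponent below $1/7$. Mao and Qu \cite{MQ1} recently reached every exponent below $1/3$ without the entropy inequality.

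These constructions rely on oscillations that carry vorticity. Elling \cite{El} proposed that vorticity is in fact the cause of non-uniqueness. He showed that the energy is the only nontrivial entropy of \eqref{pf} for $d\ge2$ and that it is strictly convex at subsonic states, and he \emph{conjectured that entropy solutions of \eqref{pf} are unique}. We know of no published proof or counterexample.

The difficulty for convex integration is that the only waves of \eqref{pf} are sound waves. They are genuinely nonlinear, so each of them resonates with its own second harmonic, and the resulting error is as large as the stress the wave is meant to remove. Related constructions avoid this by a structural assumption. Chen, Vasseur and Yu \cite{CVY2} found non-unique continuous solutions, with no entropy inequality, for one-dimensional $2\times2$ systems whose genuine nonlinearity is small compared with the curvature of the wave curves. Mao and Qu \cite{MQ2} treated elastodynamics under a null condition.

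We work on the flat torus $\Om=\R^d/\Z^d$, $d\ge2$, and assume
\begin{equation}\label{press}
p\in C^\infty((0,\infty)),\qquad p'(\vr)>0,\qquad 2p'(\vr)+\vr p''(\vr)\ne0\quad\text{for all }\vr>0.
\end{equation}
These are the usual conditions of hyperbolicity and genuine nonlinearity. They hold for $p=a\vr^\gamma$ with $a>0$, $\gamma\ge1$. Our results are the following.
\begin{itemize}
\item Elling's conjecture is false. Near every smooth solution of \eqref{pf} there are uncountably many H\"older continuous solutions of \eqref{pf}--\eqref{en} with the same initial data. Near a constant state they are global in time. See Theorem \ref{T1}.
\item Such initial data are dense, in the uniform norm, among all continuous irrotational data, see Corollary \ref{C1}.
\item Continuous potential flows can dissipate energy at a prescribed small rate, see Theorem \ref{T3}.
\item Non-uniqueness also holds for irrotational relativistic fluids, see Theorem \ref{T4}.
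\end{itemize}

The strategy has a parallel in the work of Feireisl and Li \cite{FL} on magnetohydrodynamics, which builds on Chiodaroli, Feireisl and Kreml \cite{CFK}. There, the equation that oscillations cannot handle is eliminated by a linear solution operator controlled by parabolic maximal regularity. A term invisible to the equations is then added to produce a strict subsolution, and an oscillatory lemma with variable coefficients finishes the proof. In \cite{FL} the acoustic potential is fixed and the solenoidal part of the momentum oscillates. Here only the potential is available, so each of the three steps takes a different form. The linear operator converts an arbitrary error into the stress exerted by a field of sound waves, and it exists precisely because of genuine nonlinearity. The invisible term is the stress of sound travelling along the rays of the background flow. In the oscillatory lemma, the energy is spread over many directions with random phases, so that the resonant harmonics nearly cancel.

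Several ideas are borrowed. The iteration is of the Nash type introduced for the Euler equations in \cite{DS13}. Expanding the flux to second order along characteristic waves, adding quadratic correctors, and producing non-uniqueness by a change of phase all appear in \cite{CVY2}. The estimate for random trigonometric sums goes back to Salem and Zygmund \cite{SZ}, the stabilizing feedback to Kleinman \cite{Kl}, and the transport of wave action along rays is classical \cite{Wh}.

Section \ref{S2} states the main results. In Section \ref{S3} we write the equations in terms of a Lagrangian and construct subsolutions. Section \ref{S4} contains the oscillatory lemma and the iteration. Dissipative solutions are treated in Section \ref{S5} and relativistic fluids in Section \ref{S6}.

\section{Preliminaries, main results}\label{S2}

Throughout, $I$ is either $[0,T]$ or $[0,\infty)$, and
\[
Q=I\times\Om,\qquad \beta=\tfrac1{400}.
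\]

\begin{Definition}
A pair $[\vr,v]$ of continuous functions on $Q$, with $\vr>0$, is a \emph{conservative potential flow} if \eqref{pf}, \eqref{mom} and \eqref{en} hold in the sense of distributions in the interior of $Q$.
\end{Definition}

By continuity, such a pair satisfies the weak formulation of each of these equations with the initial data $[\vr,v](0,\cdot)$. It is therefore an entropy solution both of \eqref{pf} and of the Euler system.

\begin{Theorem}\label{T1}
Let $d\ge2$ and assume \eqref{press}. Suppose that either
\begin{itemize}
\item[\rm(a)] $I=[0,T]$ and $[\overline\vr,\overline v]\in C^\infty(Q)$ is a solution of \eqref{pf} with $\overline\vr>0$, or
\item[\rm(b)] $I=[0,\infty)$ and $[\overline\vr,\overline v]$ is a constant state with $\overline\vr>0$.
\end{itemize}
Then for every $\ep>0$ there is a conservative potential flow $[\vr,v]$ on $Q$ such that
\begin{equation}\label{close}
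\big\|[\vr,v]-[\overline\vr,\overline v]\big\|_{C^\beta(Q)}<\ep
\end{equation}
and the following holds. For any times $\tau<s$ in $I$, including $\tau=0$, there are uncountably many conservative potential flows on $Q$ that satisfy \eqref{close}, coincide with $[\vr,v]$ on $[0,\tau]\times\Om$, and are pairwise distinct on $[0,s]\times\Om$.
\end{Theorem}

\begin{Remark}
Take case (b) with $\overline v=0$ and $\ep$ small. The solutions, regarded as periodic functions on $\R^d$, are global, bounded, away from vacuum and subsonic. They have no shocks, and they conserve every entropy of \eqref{pf}. This disproves the conjecture of \cite{El}. It also shows that no admissibility condition imposed on discontinuities can restore uniqueness.
\end{Remark}

\begin{Corollary}\label{C1}
Let $[\vr_0,v_0]\in C(\Om)$ with $\vr_0>0$ and $\curlx v_0=0$. Every neighbourhood of $[\vr_0,v_0]$ in $C(\Om)$ contains initial data for which, for some $T>0$, there are uncountably many conservative potential flows on $[0,T]\times\Om$.
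\end{Corollary}

Indeed, the mollified data generate a local smooth solution of the Euler system \cite{Ma}. It remains irrotational, so Theorem \ref{T1} applies with $\tau=0$.

\begin{Remark}
By weak--strong uniqueness, the initial data in Theorem \ref{T1} cannot be smooth. We have not optimized $\beta$. We make no claim about piecewise smooth solutions or about vanishing viscosity limits.
\end{Remark}

Theorem \ref{T1} is proved in the next two sections.

\section{Reformulation and construction of subsolutions}\label{S3}

\subsection{The equations in terms of a Lagrangian}

Put $n=d+1\ge3$ and $z=(z_0,\dots,z_d)=(t,x)$, and let $e_0,\dots,e_d$ be the standard basis. The symbols $\nabla$ and $\Div$ refer to $z$, and $\Div$ acts on the rows of a matrix. A field $w:Q\to\R^n$ is \emph{closed} if $\p_\mu w_\nu=\p_\nu w_\mu$ in the sense of distributions.

Let $L$ be a smooth function on an open set $\cO\subset\R^n$. Let $F(w)$ be the $(1+n)\times n$ matrix with rows
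\[
J(w)=DL(w),\qquad S_\nu(w)=w_\nu J(w)-L(w)e_\nu,\quad \nu=0,\dots,d.
\]
For a smooth closed field we have $\Div S_\nu(w)=w_\nu\Div J(w)$. We write $g=g(w)=D^2L(w)$ and $g(k,l)=k\cdot gl$, and we call $k$ \emph{null} if $g(k,k)=0$. We assume the following at every $w\in\cO$.
\begin{itemize}
\item[(A1)] There are $\mathsf a>0$, $\mathsf u\in\R^d$ and a positive definite symmetric matrix $\mathsf C$ such that
\[
g(k,k)=\mathsf a\big((k_0+\mathsf u\cdot\xi)^2-|\mathsf C\xi|^2\big)\quad\text{for }k=(k_0,\xi).
\]
Equivalently, $g$ has signature $(+,-,\dots,-)$ and $g(e_0,e_0)>0$.
\item[(A2)] $D^3L(w)[k,k,k]\ne0$ for every null vector $k\in\R^n\setminus\{0\}$.
\end{itemize}

For potential flow we take
\begin{equation}\label{ident}
w=\big(-\tfrac12|v|^2-h(\vr),\,v\big),\qquad L(w)=p(\vr).
\end{equation}
The map $[\vr,v]\mapsto w$ is a diffeomorphism onto an open set $\cO$, and
\[
J=-(\vr,\vr v),\qquad S_0=\big(E,(E+p)v\big),\qquad S_i=-(\vr v_i,\vr v_iv)-pe_i\quad(1\le i\le d).
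\]
Thus \eqref{pf}--\eqref{en} say exactly that $w$ is closed and $\Div F(w)=0$. With $\sigma=k_0+v\cdot\xi$, differentiation of $s\mapsto L(w+sk)$ gives
\[
g(k,k)=\frac{\vr}{p'}\big(\sigma^2-p'|\xi|^2\big),\qquad
D^3L[k,k,k]=\frac{\vr\,(2p'+\vr p'')}{(p')^2}\,\sigma|\xi|^2\quad\text{if $k$ is null}.
\]
Hence \eqref{press} implies (A1) and (A2).

We return to a general $L$. Set
\[
\kappa(w,\xi)=|\mathsf C\xi|-\mathsf u\cdot\xi,\qquad k(w,\xi)=(\kappa(w,\xi),\xi).
\]
Every real null vector is a multiple of $k(w,\omega)$ for some $\omega\in S^{d-1}$. Moreover, locally uniformly in $w$,
\begin{equation}\label{nonres}
g\big(k(w,\omega),k(w,\omega')\big)=\mathsf a\big(|\mathsf C\omega||\mathsf C\omega'|-\mathsf C\omega\cdot\mathsf C\omega'\big)\ge c|\omega-\omega'|^2,\qquad\omega,\omega'\in S^{d-1}.
\end{equation}
Differentiating $F$, we obtain for all $k,l,K\in\C^n$ the following identities in $\C\times\C^n$:
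\begin{align}
DF(w)[k]\,K&=g(k,K)\,(1,w)+\big(0,\ (J\cdot K)k-(J\cdot k)K\big),\label{DF}\\
D^2F(w)[k,l]\,K&=D^3L[k,l,K]\,(1,w)+\big(0,\ g(l,K)k+g(k,K)l-g(k,l)K\big).\label{D2F}
\end{align}
For a symmetric matrix $M$ we define $D^2F[M]$ and $D^3L[M,K]$ by linearity from the case $M=k\otimes k$.

Fix $\alpha=10^{-4}$. For $t\in I$ put
\[
\|f\|_{X(t)}=\sup_{0\le s\le t}\|f(s,\cdot)\|_{C^\alpha(\Om)},\qquad\|f\|_{Y(t)}=\|f\|_{X(t)}+\|\nabla f\|_{X(t)}.
\]
Their suprema over $t\in I$ are denoted by $\|f\|_X$ and $\|f\|_Y$. The Banach spaces $X$ and $Y$ consist of the continuous, respectively $C^1$, functions on $Q$ with finite norm. We shall use
\begin{equation}\label{calc}
\begin{gathered}
\|f_1f_2\|_X\le C\|f_1\|_X\|f_2\|_X,\qquad\|f_1f_2\|_Y\le C\big(\|f_1\|_X\|f_2\|_Y+\|f_1\|_Y\|f_2\|_X\big),\\
\|f\|_{C^\theta(Q)}\le C\|f\|_\infty^{1-\theta}\|f\|_{C^1(Q)}^\theta\qquad(0<\theta<1).
\end{gathered}
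\end{equation}
A map between functions on $Q$ is \emph{causal} if, for each $\tau\in I$, the restriction of the output to $[0,\tau]\times\Om$ depends only on the restriction of the input to that set. The value $\tau=0$ is included.

In view of \eqref{ident}, Theorem \ref{T1} follows from the case $R_0=0$ of the next result.

\begin{Theorem}\label{T2}
Assume {\rm(A1)} and {\rm(A2)}. Let either $I=[0,T]$ and $\bw\in C^\infty(Q;\cO)$ be a closed field with $\Div J(\bw)=0$, or $I=[0,\infty)$ and $\bw\in\cO$ be constant. For every $\ep>0$ there is $\delta_0>0$ such that, for every $(1+n)\times n$ matrix field $R_0\in Y$ with $\|R_0\|_Y\le\delta_0$, there is a closed field $w:Q\to\cO$ satisfying
\begin{equation}\label{goal}
\Div\big(F(w)+R_0\big)=0,\qquad\|w-\bw\|_{C^\beta(Q)}<\ep.
\end{equation}
Moreover, for any $\tau<s$ in $I$, there are uncountably many closed fields that satisfy \eqref{goal}, coincide with $w$ on $[0,\tau]\times\Om$, and are pairwise distinct on $[0,s]\times\Om$.
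\end{Theorem}

From now on $L$ and $\bw$ are fixed, and the constants $c,C>0$ depend only on them and on $d$ and $I$. Choose $r_0>0$ such that the closed $r_0$-neighbourhood $\cK$ of $\bw(Q)$ is contained in $\cO$. If $\Phi$ is a fixed smooth function on $\cO$ and $\|w-\bw\|_X\le r_0$, then
\begin{equation}\label{comp}
\|\Phi(w)-\Phi(\bw)\|_X\le C\|w-\bw\|_X,\qquad\|\Phi(w)\|_Y\le C(1+\|w\|_Y).
\end{equation}

\subsection{A causal solution operator}

Small oscillations of $w$ with covariance matrix $M$ change the mean of $F(w)$ by about $\frac12D^2F(w)[M]$. Sound waves oscillate in null directions, so their covariance satisfies $g:M=0$. We parametrize the symmetric matrices with this property by
\[
M=\Pi(w)m:=m-\frac{g(w):m}{g(w)(e_0,e_0)}\,e_0\otimes e_0,\qquad m\text{ symmetric},\quad m_{00}=0.
\]
For $Z=(u,m)$ with $u\in\R^n$ we define the linear expression
\[
\cA(w)Z=DF(w)[u]+\tfrac12D^2F(w)[\Pi(w)m].
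\]
Given an arbitrary matrix field $R$, we want to find $Z=(\nabla\psi,m)$ with
\begin{equation}\label{lin}
\Div\big(\cA(w)Z-R\big)=0,
\end{equation}
causally and with no loss of regularity. The potential $\psi$ alone would not suffice, since it enters through a wave operator. The unknown $m$ removes the degeneracy on the sound cone.

\begin{Lemma}\label{Lsym}
Let $w\in\cO$, $\omega\in S^{d-1}$, $(s_0,s_1)\in\C^2\setminus\{0\}$ and $K=(s_0,s_1\omega)$. Then the map $(s,m)\mapsto\big(\cA(w)(sK,m)\big)K$, with $s$ and $m$ complex, is onto $\C^{1+n}$.
\end{Lemma}

\begin{proof}
By \eqref{DF} and \eqref{D2F}, the value of the map is
\[
\big(s\,g(K,K)+\tfrac12D^3L[M,K]\big)(1,w)+(0,MgK),
\]
where $M=\Pi(w)m$ ranges over all complex symmetric matrices with $g:M=0$.

The map $M\mapsto MgK$ is onto $\C^n$. Indeed, if $l\cdot MgK=0$ for all these $M$, then $l\otimes gK+gK\otimes l$ is a multiple of $g$. Its rank is at most $2<n$, so it vanishes. Since $gK\ne0$, this gives $l=0$.

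It remains to show that $(1,w)$ is in the range. If $g(K,K)\ne0$, take $M=0$. If $g(K,K)=0$, then (A1) shows that $s_1\ne0$ and that $k=K/s_1$ is a real null vector. For $M=k\otimes k$ we have $g:M=0$ and $MgK=0$, while $D^3L[M,K]\ne0$ by (A2).
\end{proof}

\begin{Lemma}\label{Lconst}
For each constant $w\in\cK$ there is a linear operator $R\mapsto Z=(\nabla\psi,m)$, acting on $X$ and on $Y$, such that \eqref{lin} holds, $\psi(0,\cdot)=0$, and
\[
\|Z\|_{X(t)}\le C\|R\|_{X(t)},\qquad\|Z\|_{Y(t)}\le C\|R\|_{Y(t)}\qquad\text{for all }t\in I.
\]
\end{Lemma}

\begin{proof}
We use Fourier series in $x$. For $\xi=0$, Lemma \ref{Lsym} with $K=e_0$ gives a solution $\hat Z=(se_0,\hat m)$ of $(\cA\hat Z)e_0=\hat Re_0$. We take the one of least norm, which is linear in $\hat R(t,0)$ and smooth in $w$.

\emph{Step 1: a control system.} Let $\xi\in2\pi\Z^d\setminus\{0\}$ and $\omega=\xi/|\xi|$. We seek $\hat Z=((y_0,y_1\omega),\hat m)$ and write $y=(y_0,y_1,\hat m)$. The closedness condition $\p_ty_1=i|\xi|y_0$ and equation \eqref{lin} together read
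\begin{equation}\label{ode}
\p_t(P_0y-f_0)+i|\xi|(P_1y-f_1)=0,
\end{equation}
where
\begin{align*}
P_0y&=\big(y_1,\,(\cA\hat Z)e_0\big),&f_0&=(0,\hat Re_0),\\
P_1y&=\big(-y_0,\,(\cA\hat Z)(0,\omega)\big),&f_1&=(0,\hat R(0,\omega)).
\end{align*}
The map $s_0P_0+s_1P_1$ is onto for every $(s_0,s_1)\in\C^2\setminus\{0\}$. Indeed, its first component is the nonzero functional $s_0y_1-s_1y_0$, and on the kernel of this functional its second component is the map of Lemma \ref{Lsym}. In particular $P_0$ has the right inverse $P_0^+=P_0^*(P_0P_0^*)^{-1}$. Put
\[
A=-iP_1P_0^+,\qquad B=-iP_1(1-P_0^+P_0).
\]
Then $\mu P_0+iP_1=(\mu-A)P_0-B$ is onto for every $\mu\in\C$. Consequently
\begin{equation}\label{hautus}
\text{no eigenvector of $A^*$ belongs to }\ker B^*.
\end{equation}

\emph{Step 2: stabilization.} Following \cite{Kl}, let $\Gamma=\int_0^1e^{-sA}BB^*e^{-sA^*}ds$. The kernel of $\Gamma$ is an $A^*$-invariant subspace of $\ker B^*$, so $\Gamma$ is positive definite by \eqref{hautus}. The matrix $A_1=A-BB^*\Gamma^{-1}$ satisfies
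\[
A_1\Gamma+\Gamma A_1^*=-BB^*-e^{-A}BB^*e^{-A^*}.
\]
If $A_1^*l=\mu l$ with $l\ne0$, then $B^*l\ne0$ by \eqref{hautus}, and $2(\operatorname{Re}\mu)\,l^*\Gamma l\le-|B^*l|^2<0$. All these matrices depend smoothly on $(w,\omega)$. By compactness of $\cK\times S^{d-1}$, the spectrum of $A_1$ lies in a fixed compact subset of $\{\operatorname{Re}\mu<0\}$. Define
\begin{align*}
\hat V(t,\xi)&=\int_0^t|\xi|\,e^{(t-s)|\xi|A_1}(Af_0+if_1)(s,\xi)\,ds,\\
y&=P_0^+(\hat V+f_0)-(1-P_0^+P_0)B^*\Gamma^{-1}\hat V.
\end{align*}
Then $P_0y-f_0=\hat V$ and
\begin{equation}\label{par}
\p_t\hat V=|\xi|\,(A_1\hat V+Af_0+if_1)=-i|\xi|(P_1y-f_1),
\end{equation}
which is \eqref{ode}. Since $y_1(0)=0$, the first component $u$ of $Z$ equals $\nabla\psi$ with $\psi=\int_0^tu_0\,ds$. As $\cA$ and $R$ are real, we may replace $Z$ by its real part.

\emph{Step 3: maximal regularity.} Let $\Delta_j$ be the Littlewood--Paley blocks in $x$. Recall that $\|f\|_{C^\alpha}\simeq\sup_j2^{j\alpha}\|\Delta_jf\|_\infty$, and that multipliers which are smooth functions of $\xi/|\xi|$ are bounded on $C^\alpha$, see \cite[Chapter 2]{BCD}. By the spectral bound and Cauchy's formula, every $\xi$-derivative of $|\xi|e^{s|\xi|A_1(\xi/|\xi|)}$ is $O(e^{-cs})$ on a fixed annulus. After rescaling, the convolution kernel of this symbol, localized to $|\xi|\simeq2^j$, has $L^1$ norm at most $C2^je^{-c2^js}$. Therefore
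\[
\|\Delta_jV(t)\|_\infty\le C\int_0^t2^je^{-c2^j(t-s)}\,2^{-j\alpha}\|R\|_{X(t)}\,ds\le C2^{-j\alpha}\|R\|_{X(t)}.
\]
Thus $V\in X$ and $\|V\|_{X(t)}\le C\|R\|_{X(t)}$. Since $Z(t)$ is obtained from $V(t)$ and $R(t)$ by multipliers of order zero, the first estimate follows. Spatial derivatives commute with the construction. By \eqref{par}, $\p_tV$ is obtained from $\nabla_xV$ and $\nabla_xR$ by multipliers of order zero. This gives the second estimate.
\end{proof}

\begin{Lemma}\label{Lvar}
There is $\ep_0\in(0,r_0/2)$ with the following property. For $w,R\in Y$ with $\|w-\bw\|_X\le\ep_0$, equation \eqref{lin} has a solution $Z=(\nabla\psi,m)=\cG[w]R$, depending causally on $(w,R)$, such that
\[
\|Z\|_X\le C\|R\|_X,\qquad\|Z\|_Y\le C\big(\|R\|_Y+\|w\|_Y\|R\|_X\big).
\]
\end{Lemma}

\begin{proof}
\emph{Step 1: the case $w=\bw$.} We construct a causal linear operator $\cG[\bw]$ that is bounded on $X$ and on $Y$. If $\bw$ is constant, this is Lemma \ref{Lconst}. Otherwise $Q$ is compact. Take a finite smooth partition of unity $\{\zeta_j\}$ on $Q$, with supports of diameter at most $r$, with overlap bounded independently of $r$, and with $|\nabla\zeta_j|\le C/r$. Let $w_j$ be a value of $\bw$ on the support of $\zeta_j$. Let $Z_j=(\nabla\psi_j,m_j)$ be the solution given by Lemma \ref{Lconst} for $w_j$ and $R$. Put
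\[
\mathcal PR=\Big(\nabla\sum_j\zeta_j\psi_j,\ \sum_j\zeta_jm_j\Big).
\]
Since $\Div\big(\zeta_j(\cA(w_j)Z_j-R)\big)=(\cA(w_j)Z_j-R)\nabla\zeta_j$, we have $\Div(\cA(\bw)\mathcal PR)=\Div(R+\cT R)$, where
\begin{align*}
\cT R={}&\sum_j\zeta_j\big(\cA(\bw)-\cA(w_j)\big)Z_j+\sum_j\cA(\bw)(\psi_j\nabla\zeta_j,0)\\
&+\Big(\int_0^t\sum_j\big(\cA(w_j)Z_j-R\big)\nabla\zeta_j\,ds\Big)\otimes e_0.
\end{align*}
The functions $\zeta_j(\cA(\bw)-\cA(w_j))$ have $X$-norm at most $Cr^{1-\alpha}$, and their supports have bounded overlap. Also $\psi_j=\int_0^t\p_t\psi_j\,ds$. Hence
\begin{align*}
\|\cT R\|_{X(t)}&\le Cr^{1-\alpha}\|R\|_{X(t)}+C_r\int_0^t\|R\|_{X(s)}ds,\\
\|\cT R\|_{Y(t)}&\le Cr^{1-\alpha}\|R\|_{Y(t)}+C_r\int_0^t\|R\|_{Y(s)}ds+C_r\|R\|_{X(t)}.
\end{align*}
Fix $r$ with $Cr^{1-\alpha}\le1/4$. Introduce the equivalent norms $|R|_X=\sup_te^{-4C_rt}\|R\|_{X(t)}$ and $|R|_Y=\sup_te^{-4C_rt}\|R\|_{Y(t)}$. Then $\cT$ has norm at most $1/2$ with respect to $|\cdot|_X$, and at most $3/4$ with respect to $|\cdot|_X+(4C_r)^{-1}|\cdot|_Y$. We set $\cG[\bw]=\mathcal P\sum_{k\ge0}(-\cT)^k$. Each term is causal.

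\emph{Step 2: perturbation.} Let $\cT_wR=(\cA(w)-\cA(\bw))\cG[\bw]R$. If $\ep_0$ is small, \eqref{calc} and \eqref{comp} give
\[
\|\cT_wR\|_X\le\tfrac12\|R\|_X,\qquad\|\cT_wR\|_Y\le\tfrac12\|R\|_Y+C(1+\|w\|_Y)\|R\|_X.
\]
By induction, $\|\cT_w^kR\|_Y\le2^{-k}\|R\|_Y+Ck2^{1-k}(1+\|w\|_Y)\|R\|_X$. The operator $\cG[w]=\cG[\bw]\sum_{k\ge0}(-\cT_w)^k$ has the required properties.
\end{proof}

\subsection{Subsolutions}

The matrix $\Pi(w)m$ given by Lemma \ref{Lvar} has no sign, whereas a covariance must be positive. We correct this by adding a positive solution of the homogeneous problem. It plays the role of the spatially homogeneous function $\eta(t)$ in \cite{FL}.

\begin{Lemma}\label{Lpos}
There is a smooth $\overline Z=(\nabla\overline\psi,\overline m)\in Y$ such that $\Div(\cA(\bw)\overline Z)=0$ and $\overline M:=\Pi(\bw)\overline m\ge\mathrm{Id}$ on $Q$.
\end{Lemma}

\begin{proof}
If $\bw$ is constant, take $\overline\psi=0$ and let $\overline M$ be a large multiple of $\sum k\otimes k$, the sum running over a basis of null vectors.

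Now let $I=[0,T]$. Through $\bw(z)$ we regard $g$, $\kappa$ and $k$ as functions of $(z,\xi)$. Put $\gamma_0=e_0\cdot gk=\mathsf a|\mathsf C\xi|$, which is positive for $\xi\neq0$. Differentiating $g(k,k)=0$ in $\xi$ and in $z_\nu$ gives
\begin{equation}\label{rays}
gk=\gamma_0\,(1,-\nabla_\xi\kappa),\qquad2\gamma_0\,\p_\nu\kappa=-(\p_\nu g)(k,k).
\end{equation}
The vector field $\mathcal D=\p_t-\nabla_\xi\kappa\cdot\nabla_x+\nabla_x\kappa\cdot\nabla_\xi$ is divergence free and satisfies $\mathcal Dk_\nu=\p_\nu\kappa$ for $\nu=0,\dots,d$. Solve $\mathcal Df=0$ with $f(0,x,\xi)=f_0(\xi)$, where $f_0\in C_c^\infty(\R^d\setminus\{0\})$ is nonnegative and not identically zero. Since $|\nabla_x\kappa|\le C|\xi|$, the quantity $|\xi|$ changes along the characteristics by a factor between $e^{-CT}$ and $e^{CT}$. Thus $f$ is smooth, with support in a fixed annulus in $\xi$. We choose $f_0>0$ on $\{e^{-CT}\le|\xi|\le2e^{CT}\}$, so that $f(z,\xi)>0$ whenever $z\in Q$ and $1\le|\xi|\le2$. Define
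\[
\overline M(z)=\int_{\R^d}k\otimes k\,\frac f{\gamma_0}\,d\xi.
\]
Then $g:\overline M=0$. The null vectors span $\R^n$, so $\overline M\ge\mathrm{Id}$ after multiplying $f_0$ by a constant. By \eqref{rays},
\begin{equation}\label{cov}
\Div(g\overline Me_\nu)=\int\big(\p_t(fk_\nu)-\divx(fk_\nu\nabla_\xi\kappa)\big)d\xi=\int f\,\p_\nu\kappa\,d\xi=-\tfrac12\p_\nu g:\overline M.
\end{equation}

Let $\overline\psi$ be the smooth solution, with zero Cauchy data, of the linear wave equation
\[
\Div J'=0,\qquad J':=g\nabla\overline\psi+\tfrac12D^3L[\overline M,\cdot\,].
\]
By \eqref{DF} and \eqref{D2F}, the rows of $\cA(\bw)\overline Z$ are $J'$ and
\[
\bw_\nu J'+(\p_\nu\overline\psi)J-(J\cdot\nabla\overline\psi)e_\nu+g\overline Me_\nu,\qquad\nu=0,\dots,d,
\]
where $J=J(\bw)$. We have $\Div J=\Div J'=0$, $\nabla\bw_\nu=\p_\nu\bw$ and $\p_\nu J=g\,\p_\nu\bw$. So the divergence of the last expression is
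\[
\p_\nu\bw\cdot J'-g(\p_\nu\bw,\nabla\overline\psi)+\Div(g\overline Me_\nu)=\tfrac12\p_\nu g:\overline M+\Div(g\overline Me_\nu),
\]
which vanishes by \eqref{cov}.
\end{proof}

We call $(w,Z)$, with $w$ closed and $Z=(\nabla\psi,m)$, a \emph{subsolution} if $\Div(F(w)+\cA(w)Z+R_0)=0$ and $\Pi(w)m$ is positive definite. The next statement turns any field near $\bw$ that solves the equation up to a small error $\Div R$ into a subsolution.

\begin{Proposition}\label{Psub}
After decreasing $\ep_0$, the following holds. Let $0<\delta\le1$, and let $w,R\in Y$ satisfy
\begin{equation}\label{ind}
\|w-\bw\|_X\le\ep_0,\qquad\|R\|_X\le\delta,\qquad\|w\|_Y+\|R\|_Y\le\delta^{-160}.
\end{equation}
Then there is $Z=(\nabla\psi,m)$, depending causally on $(w,R)$, such that $\Div(\cA(w)Z+R)=0$ and, with $M=\Pi(w)m$,
\begin{equation}\label{sub}
\delta\,\mathrm{Id}\le M\le C\delta\,\mathrm{Id},\qquad\|Z\|_X\le C\delta,\qquad\|Z\|_Y+\|M\|_Y\le C\delta^{-160}.
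\end{equation}
\end{Proposition}

\begin{proof}
For a constant $\eta>0$ put
\[
Z=\eta\overline Z-\cG[w]\big(R+\eta(\cA(w)-\cA(\bw))\overline Z\big).
\]
The equation holds by Lemmas \ref{Lvar} and \ref{Lpos}. Moreover $|M-\eta\overline M|\le C_1(\delta+\eta\ep_0)$, where $C_1$ does not grow when $\ep_0$ is decreased. Take $\ep_0\le1/(2C_1)$ and $\eta=2(C_1+1)\delta$. Then $M\ge\delta\,\mathrm{Id}$. The remaining bounds follow from Lemma \ref{Lvar}, \eqref{calc} and \eqref{comp}.
\end{proof}

\section{Oscillatory lemma and iteration scheme}\label{S4}

\subsection{An oscillatory lemma for sound waves}

\begin{Lemma}\label{Losc}
Let $\delta>0$ be sufficiently small. Let $w$ satisfy the bounds in \eqref{ind}, and let $Z=(\nabla\psi,m)$ and $M=\Pi(w)m$ satisfy \eqref{sub}. Then there are a smooth function $\Psi$ and a smooth matrix field $U$ on $Q$, with $\Div U=0$, such that
\begin{gather}
\|\nabla\Psi\|_\infty\le C\delta^{1/2}|\log\delta|^{1/2},\qquad\|\nabla\Psi\|_{C^r(Q)}+\|U\|_{C^r(Q)}\le C\delta^{-163r}\quad(r=0,1,2),\label{o1}\\
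\big\|F(w+\nabla\psi+\nabla\Psi)-F(w)-\cA(w)Z-U\big\|_\infty\le\delta^{26/25}.\label{o2}
\end{gather}
The map $(w,Z)\mapsto(\nabla\Psi,U)$ is causal.

If $[\tau,\tau+\delta]\subset I$, there is a second smooth pair $(\Psi',U')$, with $\Div U'=0$, that satisfies \eqref{o1}, \eqref{o2} and
\begin{equation}\label{o3}
(\nabla\Psi',U')=(\nabla\Psi,U)\ \text{ on }[0,\tau]\times\Om,\qquad\max_{[\tau,\tau+\delta]\times\Om}|\nabla\Psi-\nabla\Psi'|\ge\delta^{1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\ell^{-1}$ be the smallest even integer not less than $\delta^{-162}$, and put
\[
\lambda=\frac1{\delta\ell}\le2\delta^{-163},\qquad N=\lceil\delta^{-1/12}\rceil.
\]
We shall place $nN$ plane waves of frequency about $\lambda$ in each cell of size $\ell$.

\emph{Step 1: cells.} Fix a nonnegative $\chi\in C_c^\infty((-\frac34,\frac34)^n)$ with $\sum_{j\in\Z^n}\chi^2(\cdot-j)=1$. Let $\chi_j(z)=\chi(z/\ell-j)$, where the spatial components of $j=(j_0,j')$ are taken modulo $\ell^{-1}$. We keep the indices for which $\operatorname{supp}\chi_j$ meets $Q$. Distinct overlapping cells have different parities $[j]\in(\Z/2\Z)^n$. Let $w_j$ and $M_j$ be the values of $w$ and $M$ at the point
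\[
\big(\max\{0,(j_0-1)\ell\},\ \ell j'\big)\in Q,
\]
which is not later than any point of $\operatorname{supp}\chi_j\cap Q$. Write $g_j=g(w_j)$. By \eqref{ind} and \eqref{sub},
\begin{equation}\label{freeze}
|w-w_j|+|M-M_j|\le C\delta^2\quad\text{on }\operatorname{supp}\chi_j\cap Q.
\end{equation}

\emph{Step 2: directions and amplitudes.} Take a maximal $\frac12N^{-1/2}$-separated subset of $S^{d-1}$. From each of its points draw a great circle arc of length $\frac18N^{-1/2}$. Mark $2^nnN$ equally spaced points on each arc, and assign $nN$ of them to each parity. For large $N$, any two marked points are at distance at least $N^{-2}$. Every $\omega\in S^{d-1}$ has at least $nN$ marked points of each parity within distance $N^{-1/2}$.

The symmetric matrix $M_j^{1/2}g_jM_j^{1/2}$ has trace $g_j:M_j=0$. Hence its quadratic form vanishes on the vectors of some orthonormal basis $l_1,\dots,l_n$: choose a unit vector on which the form vanishes, and repeat on the orthogonal complement. The vectors $M_j^{1/2}l_r$ are null for $g_j$, and the sum of their tensor squares is $M_j$. Thus
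\[
M_j=\sum_{r=1}^n\mu_r\,k(w_j,\omega^r)\otimes k(w_j,\omega^r),\qquad0<\mu_r\le C\delta,\quad\omega^r\in S^{d-1}.
\]
Replace each $\omega^r$ by $N$ marked points $\omega_i$ of parity $[j]$ within distance $N^{-1/2}$, using no point twice. For these points put $k_i=k(w_j,\omega_i)$ and $a_i=(2\mu_r/N)^{1/2}$. This defines $nN$ waves for the cell $j$. We index them by a set $\mathcal I_j$, these sets being disjoint. Then
\begin{equation}\label{dec}
a_i^2\le C\delta/N,\qquad\Big|\tfrac12\sum_{i\in\mathcal I_j}a_i^2\,k_i\otimes k_i-M_j\Big|\le C\delta N^{-1/2}.
\end{equation}
Moreover $|\omega_i-\omega_{i'}|\ge N^{-2}$ for distinct waves in the same cell or in overlapping cells.

\emph{Step 3: phases.} For $i\in\mathcal I_j$ let $\theta_i=\lambda k_i\cdot(z-\ell j)+\vartheta_i$ on the cube $|z-\ell j|_\infty\le\ell$. We claim that the constants $\vartheta_i$ can be chosen so that, on this cube,
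\begin{equation}\label{rand}
\begin{aligned}
\Big|\sum_{i\in\mathcal I_j}a_ik_i\cos\theta_i\Big|&\le C\delta^{1/2}|\log\delta|^{1/2},\\
\Big|\sum_{i\in\mathcal I_j}a_i^2\,k_i\otimes k_i\cos2\theta_i\Big|&\le C\delta N^{-1/2}|\log\delta|^{1/2}.
\end{aligned}
\end{equation}
Let the $\vartheta_i$ be independent and uniformly distributed in $[0,2\pi)$. Hoeffding's inequality \cite{Ho} states that a sum of independent centred real random variables, bounded in modulus by numbers $c_i$, exceeds $s(\sum c_i^2)^{1/2}$ in modulus with probability at most $2e^{-s^2/2}$. For the components of the two sums in \eqref{rand} we have $\sum c_i^2\le C\delta$ and $\sum c_i^2\le C\delta^2/N$, respectively.

In the variable $y=\lambda(z-\ell j)$ the cube has side $2/\delta$, so it has a $\delta$-net of at most $C\delta^{-2n}$ points. Taking $s$ to be a large multiple of $|\log\delta|^{1/2}$, we obtain \eqref{rand} on the whole net with positive probability. The two sums have Lipschitz constants $C(\delta N)^{1/2}$ and $C\delta$ in $y$. Hence \eqref{rand} extends to the cube.

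We make all choices in Steps 2 and 3 by a fixed rule that depends only on $\delta$, $[j]$, $w_j$ and $M_j$. Put $b_i=a_i\chi_j$ for $i\in\mathcal I_j$, and
\[
W=\sum_ib_ik_i\cos\theta_i,\qquad P_i=DF(w_j)[k_i].
\]
Then $|W|\le C\delta^{1/2}|\log\delta|^{1/2}$ by \eqref{rand}, and $P_ik_i=0$ by \eqref{DF}.

\emph{Step 4: interactions of distinct waves.} Let $\fp=(i,i',\sigma)$ range over the triples in which $\sigma=\pm1$ and $(i,i')$ is an ordered pair of distinct waves with $b_ib_{i'}\not\equiv0$ on $Q$. Let $j$ be the cell of $i$, and put
\[
b_\fp=b_ib_{i'},\qquad k_\fp=k_i+\sigma k_{i'},\qquad\theta_\fp=\theta_i+\sigma\theta_{i'}.
\]
By \eqref{freeze}, $k_{i'}=k(w_j,\omega_{i'})+O(\delta^2)$. Since $\delta^2\ll N^{-4}$, inequality \eqref{nonres} gives
\begin{equation}\label{gap}
|g_j(k_\fp,k_\fp)|\ge cN^{-4},\qquad\text{and hence}\qquad|k_\fp|\ge cN^{-2}.
\end{equation}
Define
\[
c_\fp=-\frac{D^3L(w_j)[k_i,k_{i'},k_\fp]}{4\,g_j(k_\fp,k_\fp)},\qquad P_\fp=c_\fp DF(w_j)[k_\fp]+\tfrac14D^2F(w_j)[k_i,k_{i'}].
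\]
Then $|c_\fp|+|P_\fp|\le CN^4$. When $P_\fp k_\fp$ is computed from \eqref{DF} and \eqref{D2F}, the multiples of $(1,w_j)$ cancel by the choice of $c_\fp$. The terms containing $g_j(k_i,k_{i'})$ cancel as well, and $g_j(k_i,k_i)=0$. What remains is
\begin{equation}\label{PK}
P_\fp k_\fp=\tfrac14\big(0,\ \sigma g_j(k_{i'},k_{i'})\,k_i\big)=O(\delta^2).
\end{equation}
Thus one scalar corrector serves all $1+n$ conservation laws.

At most $2^nnN$ waves are active at any point. Hence, for $r\le3$,
\begin{equation}\label{sums}
\sum_i\ell^r|\nabla^rb_i|\le C(\delta N)^{1/2}\le C\delta^{11/24},\qquad\sum_\fp\ell^r|\nabla^rb_\fp|\le C\delta N.
\end{equation}
We set
\[
\Psi=\frac1\lambda\sum_ib_i\sin\theta_i+\frac1\lambda\sum_\fp c_\fp b_\fp\sin\theta_\fp.
\]
Since $(\lambda\ell)^{-1}=\delta$ and $\delta N^5\le C\delta^{7/12}$, we get
\begin{equation}\label{gradPsi}
\nabla\Psi=W+W_1+O(\delta^{35/24}),\qquad W_1:=\sum_\fp c_\fp b_\fp k_\fp\cos\theta_\fp=O(\delta^{7/12}).
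\end{equation}
Each further derivative costs at most a factor $C\lambda$. This proves the bounds for $\Psi$ in \eqref{o1}.

\emph{Step 5: expansion of the flux.} By Taylor's formula, \eqref{gradPsi} and $|\nabla\psi|\le C\delta$,
\[
F(w+\nabla\psi+\nabla\Psi)=F(w)+DF(w)[\nabla\psi+W+W_1]+\tfrac12D^2F(w)[W,W]+O\big(\delta^{13/12}|\log\delta|^{1/2}\big).
\]
The quadratic term is
\[
\tfrac12D^2F(w)[W,W]=\tfrac14\sum_ib_i^2D^2F(w)[k_i,k_i](1+\cos2\theta_i)+\tfrac14\sum_\fp b_\fp D^2F(w)[k_i,k_{i'}]\cos\theta_\fp.
\]
By \eqref{dec}, \eqref{rand}, \eqref{freeze} and $\sum_j\chi_j^2=1$, the first term on the right equals
\[
\tfrac12D^2F(w)[M]+O\big(\delta^{25/24}|\log\delta|^{1/2}\big).
\]
In the second term, and in $DF(w)[W+W_1]$, we replace $w$ in each summand by the corresponding $w_j$. By \eqref{freeze} and \eqref{sums} this costs $O(\delta^2)$. Let $\iota$ run over all the indices $i$ and $\fp$. We have shown that
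\begin{equation}\label{exp}
F(w+\nabla\psi+\nabla\Psi)=F(w)+\cA(w)Z+\sum_\iota b_\iota P_\iota\cos\theta_\iota+O\big(\delta^{25/24}|\log\delta|^{1/2}\big).
\end{equation}

Denote the columns of $P_\iota$ by $P_\iota^\mu$, and define the columns of $U$ by
\[
U^\mu=\sum_\iota\sum_{\nu=0}^d\p_\nu\Big(\frac{b_\iota\sin\theta_\iota}{\lambda|k_\iota|^2}\,\big(P_\iota^\mu k_{\iota,\nu}-P_\iota^\nu k_{\iota,\mu}\big)\Big).
\]
By antisymmetry, $\Div U=0$. Carrying out the differentiation and using $P_ik_i=0$ and \eqref{gap}--\eqref{sums}, we find
\begin{align*}
\Big|U-\sum_\iota b_\iota P_\iota\cos\theta_\iota\Big|&\le C\sum_\iota\frac{|b_\iota||P_\iota k_\iota|+\lambda^{-1}|\nabla b_\iota||P_\iota|}{|k_\iota|}\\
&\le C\big(\delta^3N^3+\delta^{35/24}+\delta^2N^7\big)\le C\delta^{17/12}.
\end{align*}
Since $25/24>26/25$, this and \eqref{exp} prove \eqref{o2}. In the same way, $|\nabla^rU|\le C\lambda^r(\delta^{11/24}+\delta N^7)\le C\lambda^r$ for $r\le2$, which completes \eqref{o1}.

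\emph{Step 6: causality and the second pair.} On $[0,\tau]\times\Om$, the fields $\nabla\Psi$ and $U$ involve only the cells whose supports meet this set. For these cells $w_j$ and $M_j$ are evaluated at times in $[0,\tau]$. This proves causality.

If $[\tau,\tau+\delta]\subset I$, choose a cell $j$ supported in $(\tau,\tau+\delta)\times\Om$, and add $\pi$ to $\vartheta_i$ for all $i\in\mathcal I_j$. This preserves \eqref{rand}. Steps 4 and 5 then give a pair $(\Psi',U')$ that satisfies \eqref{o1} and \eqref{o2} and equals $(\Psi,U)$ outside $\operatorname{supp}\chi_j$.

On the cube $|z-\ell j|_\infty\le\ell/4$ we have $\chi_j=1$, and no other cell is active. There $\nabla\Psi-\nabla\Psi'=2W+O(\delta^{7/12})$ by \eqref{gradPsi}. By \eqref{gap} and $\lambda\ell=1/\delta$, the averages of $\cos\theta_\fp$ and $\cos2\theta_i$ over this cube are $O(\delta N^2)$. Using \eqref{dec} and \eqref{sums}, we see that the average of $|W|^2$ is
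\[
\operatorname{tr}M_j+O\big(\delta N^{-1/2}+\delta^2N^3\big)\ge\delta,
\]
because $\operatorname{tr}M_j\ge3\delta$. Hence $|W|\ge\delta^{1/2}$ at some point of the cube, and \eqref{o3} follows.
\end{proof}

\subsection{Iteration scheme}

We now prove Theorem \ref{T2}. Let $\delta_0>0$ be small and put $\delta_{q+1}=\delta_q^{51/50}$. In this subsection the subscript $q$ numbers the iterates. Starting from $w_0=\bw$ and the given $R_0$, we construct closed fields $w_q\in Y$ and matrix fields $R_q\in Y$ that satisfy \eqref{ind} with $\delta=\delta_q$, together with
\begin{equation}\label{inv}
\Div\big(F(w_q)+R_0\big)=\Div R_q.
\end{equation}
For $q=0$ these conditions hold if $\delta_0$ is small, because $\Div F(\bw)=0$.

Given $(w_q,R_q)$, apply Proposition \ref{Psub} and then Lemma \ref{Losc}, with $\delta=\delta_q$. Set
\[
w_{q+1}=w_q+\nabla\psi+\nabla\Psi,\qquad R_{q+1}=F(w_{q+1})-F(w_q)-\cA(w_q)Z-U.
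\]
The field $w_{q+1}$ is closed. Since $\Div U=0$ and $\Div(\cA(w_q)Z)=-\Div R_q$, relation \eqref{inv} holds for $q+1$. By \eqref{sub}, \eqref{o1}, interpolation, and the inequality $163(1+\alpha)<163.1$, we have
\begin{equation}\label{incr}
\|w_{q+1}-w_q\|_\infty\le\delta_q^{0.495},\qquad\|w_{q+1}-w_q\|_Y+\|U\|_Y\le\delta_q^{-163.1}.
\end{equation}
As $0.495(1-\beta)-163.1\beta>0.08$, another interpolation gives
\begin{equation}\label{hol}
\|w_{q+1}-w_q\|_{C^\beta(Q)}\le\delta_q^{1/20}.
\end{equation}
We take $\delta_0$ so small that $\sum_q\delta_q^{1/20}<\ep$ and that \eqref{hol}, summed over the steps made so far, implies $\|w_{q+1}-\bw\|_X\le\ep_0$. This is possible because $\alpha<\beta$. Then \eqref{calc}, \eqref{comp} and \eqref{incr} yield
\[
\|w_{q+1}\|_Y+\|R_{q+1}\|_Y\le C\delta_q^{-163.1}\le\delta_q^{-163.2}=\delta_{q+1}^{-160}.
\]
Interpolating between this bound and \eqref{o2}, we obtain
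\[
\|R_{q+1}\|_X\le C\delta_q^{1.04(1-\alpha)-163.1\alpha}\le C\delta_q^{1.023}\le\delta_{q+1}.
\]
No constant depends on $q$, so the induction closes.

By \eqref{hol}, the fields $w_q$ converge in $C^\beta(Q)$ to a closed field $w$ with values in $\cK$. Since $R_q\to0$ uniformly, \eqref{inv} shows that $w$ satisfies \eqref{goal}.

It remains to prove that $w$ branches. Fix $\tau<s$ in $I$ and $q_0$ with $\delta_{q_0}\le s-\tau$. For each set $\mathcal J\subset\{q_0,q_0+1,\dots\}$, repeat the iteration, using the second pair $(\Psi',U')$ of Lemma \ref{Losc} at the steps $q\in\mathcal J$. All estimates are unchanged. We obtain a closed field $w^{\mathcal J}$ satisfying \eqref{goal}, and $w^\emptyset=w$. By causality, \eqref{o3} and induction on $q$, the restriction of $(w_q^{\mathcal J},R_q^{\mathcal J})$ to $[0,\tau]\times\Om$ does not depend on $\mathcal J$. Hence $w^{\mathcal J}=w$ on this set.

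Let $\mathcal J\ne\mathcal J'$, and let $q$ be the least integer that belongs to exactly one of the two sets. The two iterations produce the same pair $(w_q,R_q)$, and hence the same $Z$ at step $q$. By \eqref{o3} and \eqref{incr},
\[
\max_{[\tau,s]\times\Om}|w^{\mathcal J}-w^{\mathcal J'}|\ge\delta_q^{1/2}-2\sum_{q'>q}\delta_{q'}^{0.495}\ge\delta_q^{1/2}-4\delta_q^{0.5049}>0,
\]
provided $\delta_0$ is small. There are uncountably many sets $\mathcal J$. This proves Theorem \ref{T2}, and with it Theorem \ref{T1}. \qed

\section{Strictly dissipative solutions}\label{S5}

A piecewise smooth potential flow loses energy only at shocks. The term $R_0$ in Theorem \ref{T2} shows that rougher flows can lose energy with neither shocks nor vorticity.

\begin{Theorem}\label{T3}
Under the hypotheses of Theorem \ref{T1}, let $D\in C^\infty(Q)$ be nonnegative. In case {\rm(b)}, assume that $\int_0^tD\,ds$ is bounded on $Q$ together with its derivatives up to order two. Then, for every $\ep>0$ and every sufficiently small $c_0>0$, the conclusion of Theorem \ref{T1} holds for continuous solutions of \eqref{pf}, \eqref{mom} and
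\[
\p_tE+\divx\big((E+p(\vr))v\big)=-c_0D.
\]
\end{Theorem}

\begin{proof}
Apply Theorem \ref{T2} with the matrix $R_0$ whose row corresponding to $S_0$ is $c_0\big(\int_0^tD\,ds\big)e_0$ and whose other rows vanish.
\end{proof}

For example, $D=e^{-t}$ gives global continuous entropy solutions that dissipate energy everywhere. Prescribing the dissipation in addition to the initial data still does not determine the flow.

\section{Extension to relativistic fluids}\label{S6}

Consider a perfect fluid in Minkowski space of signature $(+,-,\dots,-)$, periodic in space. Let $u$ be its unit velocity vector and $e>0$ its energy density, and let $p=c_s^2e$ with a constant $0<c_s<1$. Put $r=(1+c_s^2)/(2c_s^2)>1$ and $\mathfrak h=p^{1/(2r)}$. The flow is called irrotational if the field $w_\mu=\mathfrak h\,u_\mu$ is closed. The conservation laws for energy--momentum and for the entropy current are
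\begin{equation}\label{rel}
\p_\mu\big((e+p)u^\mu u_\nu-p\,\delta^\mu_\nu\big)=0,\qquad\p_\mu\big(\mathfrak h^{2r-1}u^\mu\big)=0,
\end{equation}
with summation over $\mu$.

\begin{Theorem}\label{T4}
Let $d\ge2$. The conclusion of Theorem \ref{T1} holds for continuous irrotational weak solutions $[e,u]$ of \eqref{rel}, near any smooth irrotational solution on $[0,T]\times\Om$ and near any constant state on $[0,\infty)\times\Om$.
\end{Theorem}

\begin{proof}
Write $w=(w_0,w')$, and take $L(w)=(w_0^2-|w'|^2)^r=p$ on $\cO=\{w_0>|w'|\}$. Then $J^\mu=2r\mathfrak h^{2r-1}u^\mu$ and $e+p=2rp$, so \eqref{rel} is the system $\Div F(w)=0$. At $w=e_0$ we compute
\[
g(k,k)=2r\big((2r-1)k_0^2-|\xi|^2\big),\qquad D^3L[k,k,k]=-8r(r-1)(2r-1)k_0^3\quad\text{if }g(k,k)=0.
\]
Thus $g$ has signature $(+,-,\dots,-)$, it is positive on every vector that is timelike for the Minkowski metric, and (A2) holds. These properties extend to all of $\cO$ because $L$ is homogeneous and Lorentz invariant. In particular $g(e_0,e_0)>0$ on $\cO$, which gives (A1). Theorem \ref{T2} with $R_0=0$ completes the proof.
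\end{proof}

\end{document}
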